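\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ol}{\overline}
\newcommand{\ra}{\rightarrow}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Quasi-isometries of subdirect products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every quasi-isometry between finitely generated full subdirect products of non-elementary hyperbolic groups extends to a product of quasi-isometries of the factors. We use this to classify the finitely presented subgroups of direct products of free groups up to quasi-isometry.
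\end{abstract}

\maketitle

\section{Introduction}

Subgroups of direct products of free groups supply many standard examples in group theory, among them Mihailova's fiber products \cite{mih} and the groups of Stallings and Bieri \cite{sta,bie}. The algebraic structure of the finitely presented ones is well understood \cite{br,bm,bhms}. Their large scale geometry has been studied through finiteness properties and Dehn functions \cite{cf,lit}. The problems of describing their quasi-isometries, and of classifying them up to quasi-isometry, have as far as we know remained open. Here we solve both.

Call $H\subset G_1\times\dots\times G_n$ a \emph{full subdirect product} if it projects onto each $G_i$ and meets each $G_i$ in an infinite subgroup. Such a subgroup may have infinite index, and may be badly distorted. Its geometry nevertheless remembers the ambient product:

\begin{theorem}\label{main}
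Let $H\subset G_1\times\dots\times G_n$ and $H'\subset G'_1\times\dots\times G'_{n'}$ be finitely generated full subdirect products of non-elementary hyperbolic groups, and let $f:H\ra H'$ be a quasi-isometry. Then $n=n'$, and after reordering the factors there are quasi-isometries $u_i:G_i\ra G_i'$ such that $f$ is at bounded distance from the restriction of $u_1\times\dots\times u_n$.
\end{theorem}

Suppose now that the factors are free and $H$ is finitely presented. Then $G_i/(H\cap G_i)$ is virtually a lattice in a simply connected nilpotent Lie group $N_i$, and the image of $H$ is virtually a lattice in a closed connected subgroup $M\subset N_1\times\dots\times N_n$; see Section \ref{secsubdirect}. We call $(N_1,\dots,N_n;M)$ the \emph{model} of $H$. Two models are \emph{isomorphic} if, after reordering, there are isomorphisms $N_i\ra N_i'$ whose product carries $M$ onto $M'$.

\begin{theorem}\label{classification}
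Every finitely presented subgroup of a direct product of finitely many free groups is virtually $\Z^k\times H$, where $H$ is a finitely presented full subdirect product of $n\geq0$ nonabelian free groups. Two such groups $\Z^k\times H$ and $\Z^{k'}\times H'$ are quasi-isometric if and only if $k=k'$ and the models of $H$ and $H'$ are isomorphic.
\end{theorem}

For the Stallings--Bieri groups, $N_i=\R$ and $M$ is the hyperplane $\sum t_i=0$. For another example, map four free groups onto cyclic subgroups of $\Z^2$ which lie on four distinct lines, and take the kernel of the sum of these maps. Two such kernels are quasi-isometric exactly when the lines have the same cross-ratio, up to order.

Without finite presentability one cannot expect such a list:

\begin{corollary}\label{fiber}
Let $F\ra Q$ and $F'\ra Q'$ be non-injective epimorphisms from finitely generated nonabelian free groups to finitely presented groups. The fiber products $F\times_QF$ and $F'\times_{Q'}F'$ are quasi-isometric if and only if $Q$ and $Q'$ are.
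\end{corollary}

Theorem \ref{main} also describes the groups quasi-isometric to $H$.

\begin{corollary}\label{rigidity}
Let $H$ be a finitely generated full subdirect product of $n$ groups, each a nonabelian free group or a closed hyperbolic surface group. Let $\Gamma$ be a finitely generated group quasi-isometric to $H$. Then a finite index subgroup of $\Gamma$ acts properly and isometrically on a product of $n$ locally finite trees and hyperbolic planes, and cocompactly on each factor. Its orbits lie at finite Hausdorff distance from the image of $H$ under a product of quasi-isometries.
\end{corollary}

The proof of Theorem \ref{main} rests on the method of Bestvina, Kleiner and Sageev \cite{bks}. One replaces a top-dimensional object in a CAT(0) space by the support set of its homology class, and uses the fact that geodesics can be prolonged inside a support set. In our case $H$ contains a product of $n$ free groups, and the relevant CAT(0) space is an asymptotic cone of $\prod G_i'$, which is a product of $n$ trees. Since $H'$ may be distorted, flats need not map to quasiflats there. However, a counting argument shows that randomly chosen orthants embed, and that their images branch along every wall. Support sets force such an embedding to be a product, and a maximum principle turns this into a statement with bounded error.

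\bigskip
{\bf Remarks.}
\begin{enumerate}
\item When $H$ and $H'$ are the whole products, Theorem \ref{main} is due to Kapovich, Kleiner and Leeb \cite{kkl}. Support sets in asymptotic cones, and the recognition of walls by branching, go back to \cite{kl}; see also \cite{fw}.
\item The idea that exponential growth produces undistorted directions for a coarse embedding appears in \cite[7.E$_2$]{gro} and \cite{ben}. Hagen and Sisto \cite{hs} use coarse embeddings of products of trees as quasi-isometry invariants.
\item The matching of trees in Lemma \ref{lemlift} is modeled on constructions of Whyte \cite{why} and of Behrstock and Neumann \cite{bn}. Lemma \ref{lemhyers} is a version of a theorem of Hyers \cite{hye}.
\item The group $\Gamma$ in Corollary \ref{rigidity} need not virtually embed in a product of free groups and surface groups, as the simple lattices of \cite{bumo} show. We do not prove a classification when there are surface factors, since Lemma \ref{lemlift} is special to trees.
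\end{enumerate}

\tableofcontents

\section{Preliminaries}

Products carry the $\ell^2$ metric, and subscripts on points and maps denote coordinates. The inclusion of a finitely generated subgroup is a coarse embedding. Thus two maps into $H$ are at bounded distance in $H$ if and only if they are so in the ambient product. A coarse equivalence between finitely generated groups is a quasi-isometry.

\subsection{Subdirect products}\label{secsubdirect}
Let $H$ be a full subdirect product of non-elementary hyperbolic groups $G_i$. Then $L_i:=H\cap G_i$ is an infinite normal subgroup of $G_i$, so it contains a free group of rank two. Put $Q_i:=G_i/L_i$, and let $\ol H$ be the image of $H$ in $\prod Q_i$. Then $H$ is the full preimage of $\ol H$, and $\ol H\cap Q_i$ is trivial.

\begin{theorem}[\cite{bm,bhms}]\label{thmbhms}
A full subdirect product $H$ of finitely generated nonabelian free groups $G_i$ is finitely presented if and only if its image in $G_i\times G_j$ has finite index for all $i\neq j$. In that case each $Q_i$ is virtually nilpotent.
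\end{theorem}

In this situation choose torsion-free nilpotent subgroups $Q_i^0\subset Q_i$ of finite index. Let $N_i$ be the Malcev completion of $Q_i^0$, and let $M\subset\prod N_i$ be that of $\ol H\cap\prod Q_i^0$. This is the model of $H$. It satisfies
\begin{equation}\label{eqnmodel}
M\cap N_i=1,\qquad M\ra N_i\ \text{ and }\ M\ra N_i\times N_j\ (i\neq j)\ \text{ are onto}.
\end{equation}
There are quasi-isometries $Q_i\ra N_i$ whose product takes $\ol H$ to a set at finite Hausdorff distance from $M$.

A map between simply connected nilpotent Lie groups is \emph{polynomial} if it is so in exponential coordinates, or equivalently in Malcev coordinates. For each closed connected subgroup $M\subset N$ there is a polynomial map $N\ra\R^d$ whose fibers are the cosets $Mx$ \cite[Chapter 1]{cg}. Bounded polynomials are constant, so:
\begin{equation}\label{eqncoset}
\begin{array}{c}
\text{a polynomial map into $N$ whose image lies in a bounded}\\
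\text{neighborhood of $M$ has its image in a single coset $Ma$.}
\end{array}
\end{equation}

\subsection{Trees}
Asymptotic cones of hyperbolic graphs are complete $\R$-trees. A product of $m$ such trees is CAT(0), and its compact subsets have topological dimension at most $m$.

Let $A$ be a closed subtree of an $\R$-tree. The nearest point projection to $A$ is locally constant off $A$. This gives the following fact, which we use twice.

\begin{lemma}\label{lemdiverge}
Suppose two paths $v,v'$ start at distinct points of $A$, and lie outside $A$ for all $s>0$. Then $d(v(s),v'(s))\geq d(v(s),A)+d(v'(s),A)$.
\end{lemma}

\subsection{Locally finite homology}
For a locally compact separable metric space $Z$, let $H_k(Z)$ be Borel--Moore homology with coefficients in $\Z/2$. This is the dual of compactly supported \v Cech cohomology; see \cite[Chapter V]{bre}. Classes push forward under proper maps and restrict to open subsets. A closed subset $Z_0\subset Z$ gives an exact sequence
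$$
H_{k+1}(Z\setminus Z_0)\ra H_k(Z_0)\ra H_k(Z)\ra H_k(Z\setminus Z_0).
$$
For a compact pair, $H_k(K\setminus K_0)$ is the \v Cech homology of $(K,K_0)$. The groups vanish for $k>\dim Z$. For a connected $n$-manifold, $H_n$ is generated by the fundamental class.

Suppose $\dim Z\leq n$. The \emph{support} of $\alpha\in H_n(Z)$ is the closed set of points which have no open neighborhood on which $\alpha$ vanishes. By the Mayer--Vietoris sequence, a class with empty support is zero. The exact sequence then gives:
\begin{itemize}
\item[(S1)] $\alpha$ is the image of a class in $H_n(\supp\alpha)$.
\item[(S2)] If $Z$ is closed in $Z'$ and $\dim Z'\leq n$, then $\alpha$ and its image in $H_n(Z')$ have the same support.
\end{itemize}

\section{Support sets in products of trees}

The main result of this section is Proposition \ref{propbranching}, which says that an embedded box is a product if it branches along its walls. Throughout, $Y=Y_1\times\dots\times Y_n$ is a product of complete $\R$-trees.

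\subsection{The geodesic extension property}
Let $O\subset Y$ be open. A \emph{support set in $O$} is the support of a class in $H_n(K\cap O)$, for some compact $K\subset Y$.

Here is the example we need. Let $B\subset\R^n$ be a closed cube, let $\phi:B\ra Y$ be continuous, and put $O:=Y\setminus\phi(\partial B)$. The fundamental class of $\phi^{-1}(O)$ pushes forward to $H_n(\phi(B)\cap O)$. Denote its support by $S(\phi)\subset\phi(B)$. Suppose $W$ is an open subset of the interior of $B$, the map $\phi$ is injective on $W$, and $\phi^{-1}(\phi(W))=W$. Then $\phi$ maps $W$ homeomorphically to an open subset of $\phi(B)$, so
\begin{equation}\label{eqninsupport}
\phi(W)\subset S(\phi).
\end{equation}

The next lemma is the extension property of \cite{bks}, and the proof is their coning argument.

\begin{lemma}\label{lemextend}
Let $S$ be a support set in $O$, let $y\in S$, and suppose the closed ball $\ol B(y,r)$ lies in $O$. For each $p\neq y$ there is a point $y'\in S$ with $d(y,y')=r$ and $y\in\ol{py'}$.
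\end{lemma}
\begin{proof}
The sets $Z:=S\cap\ol B(y,r)$ and $Z_0:=\{z\in Z\mid d(y,z)=r\}$ are compact. Let $K$ and $K_0$ be their geodesic cones from $p$, with $K_0=\{p\}$ if $Z_0$ is empty. Both cones are compact and contractible, so $H_n(K\setminus K_0)=0$.

Suppose $y\notin K_0$. Then $Z\setminus K_0$ is an open neighborhood of $y$ in $S$, and by (S1) it carries a class whose support contains $y$. It is also closed in $K\setminus K_0$. By (S2) the image of this class in $H_n(K\setminus K_0)$ is nonzero, a contradiction. Hence $y\in K_0$.
\end{proof}

\subsection{Local structure}
An \emph{orthant at $y$} is a product of nontrivial segments, one in each $Y_j$, starting at $y_j$. Its \emph{interior} is the product of the open segments. Near $y$, two orthants either coincide or have disjoint interiors.

\begin{lemma}\label{lemlocal}
Near each of its points $y$, a support set $S$ coincides with a finite union of orthants at $y$.
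\end{lemma}
\begin{proof}
Choose $r>0$ with $\ol B(y,2r)\subset O$, and fix $j$. By compactness there is a finite set $C_j\subset Y_j$ whose open $r$-neighborhood contains the projection of $S\cap\ol B(y,2r)$.

Let $w\in S\cap B(y,r)$ with $w_j\neq y_j$. Apply Lemma \ref{lemextend} at $w$, taking for $p$ the point obtained from $w$ by changing its $j$-th coordinate to $y_j$. Only the $j$-th coordinate varies along the prolonged geodesic. We get $w'\in S\cap\ol B(y,2r)$ with $w_j\in\ol{y_jw'_j}$ and $d(w_j,w_j')=r$. Some $c\in C_j$ has $d(c,w_j')<r$, and then $w_j\in\ol{y_jc}$. Thus the $j$-th projection of $S\cap B(y,r)$ lies in a finite tree.

It follows that near $y$ the set $S$ lies in a product of finite stars centered at the points $y_j$. The open $n$-cells of this product are open subsets of it, and they are connected manifolds. By (S1) and (S2), each of them is contained in $S$ or disjoint from $S$. The rest of the product has dimension less than $n$, so it contains no nonempty open subset of $S$. Hence $S$ is locally the closure of the open cells it contains.
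\end{proof}

\subsection{Branching boxes}

\begin{definition}
A continuous injection $\phi:(0,\infty)^n\ra Y$ is \emph{branching} if the following holds. Let $B$ be a closed cube in the domain with center $z$, let $i$ be an index, and put $B^-:=\{z'\in B\mid z'_i\leq z_i\}$. Then there is a continuous map $\phi':B\ra Y$ which agrees with $\phi$ on $B^-$, such that $\phi'(B\setminus B^-)$ is disjoint from $\phi(B)$.
\end{definition}

\begin{proposition}\label{propbranching}
If $\phi$ is branching, there is a permutation $\si$ such that $\phi_{\si(i)}(z)$ depends only on $z_i$, for every $i$.
\end{proposition}
\begin{proof}
Fix a point $z$ and a cube $B$ centered at $z$, and put $y:=\phi(z)$. By \eqref{eqninsupport}, $S:=S(\phi|_B)$ is the image of the interior of $B$. Near $y$ it is a finite union of orthants.

\emph{Step 1. Near $y$, the interior of each orthant of $S$ pulls back into a single open orthant of $\R^n$ with vertex $z$.}
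Fix $i$, and take $\phi'$ as in the definition. Then $y\notin\phi'(\partial B)$. By \eqref{eqninsupport}, $S':=S(\phi')$ contains the image of the interior of $B^-$. Also $S'\cap\phi(B)\subset\phi(B^-)$. Hence $S\cap S'=\phi(B^-)$ near $y$. By Lemma \ref{lemlocal}, the interior of an orthant of $S$ is either contained in $S'$ or disjoint from it, near $y$. Its preimage is open, and therefore misses the hyperplane $\{z_i'=z_i\}$. This holds for every $i$, which proves the claim.

\emph{Step 2. The inverse of $\phi$ is a product on each small orthant.}
Let $P$ be the interior of a small orthant of $S$ at $y$. It is an open Euclidean box, and $\psi:=\phi^{-1}|_P$ is a homeomorphism onto an open subset of $\R^n$. Let $w\in P$, and apply Step 1 at $\psi(w)$. Each of the $2^n$ orthants of $P$ at $w$ is mapped into a single orthant at $\psi(w)$. Since $\psi$ is a local homeomorphism, the germs of orthants at $w$ are mapped bijectively onto the germs of orthants at $\psi(w)$.

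Faces of orthants are intersections of orthants. So $\psi$ induces an isomorphism of the two face posets, each of which is that of a cross-polytope. Such an isomorphism takes opposite vertices to opposite vertices. Thus, near $w$, the map $\psi$ takes the $n$ coordinate lines through $w$ to the $n$ coordinate lines through $\psi(w)$.

Therefore $\psi$ takes each segment of $P$ parallel to the $j$-th axis to a segment parallel to a coordinate axis. By continuity this axis depends only on $j$, and different $j$ give different axes. Hence $\psi$ is a product map up to a permutation, on $P$ and so on its closure.

\emph{Step 3.}
By Step 2, each set $\psi(\ol P)$ is a box with a vertex at $z$. These boxes cover a neighborhood of $z$. So for each orthant at $z$ there is a permutation $\si$ such that, in this orthant and near $z$, moving in the $i$-th direction changes only the coordinate $\phi_{\si(i)}$. Two adjacent orthants share $n-1$ directions, and so have the same permutation. Thus one permutation works in a neighborhood of $z$. It is locally constant in $z$, hence constant.
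\end{proof}

\section{Maps with small fibers}

In this section $T$ is the vertex set of the $4$-regular tree, and $Y=Y_1\times\dots\times Y_m$ is a fixed product of vertex sets of hyperbolic graphs of bounded valence. We assume $n\geq1$.

\begin{definition}
A map $f:T^n\ra Y$ has \emph{small fibers}, with constant $C\geq2$, if it is $C$-Lipschitz and each $R$-ball of $T^n$ contains at most $C^{r+1}(R+1)^C$ points which map into a given $r$-ball of $Y$.
\end{definition}

Fix $C$, and put $c:=\log2/\log C$. Take a sequence $f^k$ of such maps, base points $x^k\in T^n$, scales $R_k\ra\infty$, and a nonprincipal ultrafilter $\omega$. Rescaling by $1/R_k$ about $x^k$ and $f^k(x^k)$ gives a $C$-Lipschitz \emph{limit map}
$$
g:T_1^\omega\times\dots\times T_n^\omega\ra Y^\omega=Y_1^\omega\times\dots\times Y_m^\omega
$$
between products of $\R$-trees.

\subsection{Generic orthants}

\begin{lemma}\label{lemgeneric}
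Let $E_i\subset T_i^\omega$ be countable sets, and let $A\subset Y^\omega$ be compact. One can choose a unit speed ray $\tau_t$ starting at each point $t$ of each $E_i$, so that for every $x\in\prod E_i$ the map
$$
\phi_x(z):=g(\tau_{x_1}(z_1),\dots,\tau_{x_n}(z_n)),\qquad z\in[0,\infty)^n,
$$
satisfies
\begin{equation}\label{eqngeneric}
d(\phi_x(z),\phi_x(z'))\geq c\|z-z'\|_\infty,\qquad d(\phi_x(z),A)\geq c\|z\|_\infty.
\end{equation}
Given two limit maps built with the same $x^k$, $R_k$ and $\omega$, and a compact set for each, the same rays can be used for both.
\end{lemma}
\begin{proof}
Represent each $t\in E_i$ by vertices $t^k\in T$. Let $\tau^k_t$ be a uniformly random non-backtracking ray from $t^k$, chosen independently for different pairs $(i,t)$. Let $p^k_x(z)\in T^n$ be the point with coordinates $\tau^k_{x_i}(\lfloor R_kz_i\rfloor)$.

Fix $x$ and $z\neq z'$. After exchanging $z$ and $z'$ if necessary, $s:=z_i-z_i'=\|z-z'\|_\infty$ for some $i$. Condition on the first $\lfloor R_kz_i'\rfloor$ steps of $\tau^k_{x_i}$ and on all the other rays. This fixes $p^k_x(z')$, and leaves $p^k_x(z)$ uniformly distributed over at least $3^{sR_k-1}$ points in a ball of radius $sR_k+1$. So the probability that their images under $f^k$ lie within $csR_k$ of each other is at most
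$$
C^{csR_k+1}(sR_k+2)^C\,3^{1-sR_k}=3C\,(sR_k+2)^C\,(2/3)^{sR_k}.
$$
This tends to zero. Taking $s=\|z\|_\infty>0$, the same bound holds for the probability that $f^k(p^k_x(z))$ lies within $csR_k$ of a prescribed point of $Y$.

Let $z,z'$ range over rational points. Let the prescribed points range over sequences representing a countable dense subset of $A$. This gives countably many events to avoid, also when there are two maps. Any finite number of them can be avoided for all large $k$. Choose the rays so that the first $q$ events are avoided, where $q\ra\infty$ with $k$. Their ultralimits satisfy \eqref{eqngeneric} on dense sets, hence everywhere.
\end{proof}

In particular $Y^\omega$ contains an embedded $n$-cube, so:

\begin{corollary}\label{corrank}
If there is a map $T^n\ra Y$ with small fibers, then $n\leq m$.
\end{corollary}

For the rest of the section we assume $m=n$.

\subsection{Limit maps split}

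\begin{lemma}\label{lemsplit}
For each limit map $g$ there is a permutation $\si$ such that $g_{\si(i)}(x)$ depends only on $x_i$, for every $i$.
\end{lemma}
\begin{proof}
There are finitely many permutations, so it suffices to prove this on a product $E=\prod E_i$ of finite sets. Let $A_j$ be the convex hull of $g_j(E)$, and apply Lemma \ref{lemgeneric} with $A=\prod A_j$.

We claim that each $\phi_x$ is branching. Let $B$, $z$ and $i$ be given. Apply Lemma \ref{lemgeneric} again, using the compact set $\phi_x(B)$, the single point $\tau_{x_i}(z_i)$ in the $i$-th factor, and a countable dense subset of the ray $\tau_{x_l}$ in each other factor. We get a ray $\tau'$ from $\tau_{x_i}(z_i)$ such that
$$
d\big(g(\tau_{x_1}(z'_1),\dots,\tau'(s),\dots,\tau_{x_n}(z'_n)),\ \phi_x(B)\big)\geq cs
$$
for all $s\geq0$ and all $z'$. Replacing $\tau_{x_i}(z_i+s)$ by $\tau'(s)$ for $s>0$ defines the required map $\phi'$.

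By Proposition \ref{propbranching} and continuity, $\phi_x$ is a product map on $[0,\infty)^n$, up to a permutation $\si_x$.

Let $x,x'\in E$ differ only in the $i$-th coordinate, and let $l\neq i$. Write $e_l$ for the $l$-th basis vector. The paths $\phi_x(se_l)$ and $\phi_{x'}(se_l)$ stay a bounded distance apart. They are unbounded, and they move only in the factors $\si_x(l)$ and $\si_{x'}(l)$ respectively. So these two indices are equal, say to $j$. By \eqref{eqngeneric}, the $j$-th coordinates of both paths are at distance at least $cs$ from $A_j$. By Lemma \ref{lemdiverge} they start at the same point.

Thus $\si_x=\si_{x'}$, and $g_{\si_x(l)}(x)=g_{\si_x(l)}(x')$ for all $l\neq i$. The lemma follows.
\end{proof}

\subsection{Bounded error}
Put $\eps:=c/20$. Say that $f$ has \emph{type $\si$ at $(x,R)$} if for every $i$:
\begin{itemize}
\item[(i)] $d(f_j(y),f_j(y'))\leq\eps R$ whenever $j\neq\si(i)$ and $y,y'\in B(x,R)$ differ only in the $i$-th coordinate;
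\item[(ii)] $d(f_{\si(i)}(x),f_{\si(i)}(y))\geq3\eps R$ for some $y\in B(x,R/4)$ which differs from $x$ only in the $i$-th coordinate.
\end{itemize}

Suppose a limit map $g$ has permutation $\si$. Then $f^k$ has type $\si$ at $(x^k,R_k)$ for $\omega$-almost all $k$. Indeed (i) follows from Lemma \ref{lemsplit}, and (ii) follows from it together with \eqref{eqngeneric} at $z=e_i/5$, $z'=0$. Arguing by contradiction, we find $R_0\geq2$, depending only on $C$ and $Y$, such that every $f$ has some type at every $(x,R)$ with $R\geq R_0$.

If $d(x,x')\leq R/2$ and $R\leq R'\leq2R$, then (ii) at $(x,R)$ and (i) at $(x',R')$ force the two types to agree. So the type is a single permutation $\si_f$, independent of $x$ and $R\geq R_0$. The permutation of a limit map is $\si_{f^k}$ for $\omega$-almost all $k$.

An \emph{$i$-slice} is a copy of $T$ in $T^n$ obtained by fixing all coordinates but the $i$-th.

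\begin{proposition}\label{propcompare}
There is a constant $D=D(C,Y)$ with the following property. Suppose $f,f':T^n\ra Y$ have small fibers with constant $C$, and are at finite distance from each other on an $i$-slice $\Lambda$. Then $\si_f(i)=\si_{f'}(i)$. If $j$ denotes this index, then $d(f_j,f'_j)\leq D$ on $\Lambda$.
\end{proposition}
\begin{proof}
Put $j:=\si_f(i)$ and take $x\in\Lambda$. By (ii) for $f$, for all large $R$ there is a point $y\in\Lambda\cap B(x,R/4)$ with $d(f'_j(x),f'_j(y))>\eps R$. By (i) for $f'$, we get $\si_{f'}(i)=j$.

Suppose there is no such $D$. Then we have sequences $f^k$, $f'^k$, $\Lambda_k$, with $i$ and $j$ fixed, such that the finite numbers
$$
R_k:=\sup_{\Lambda_k}d(f^k_j,f'^k_j)
$$
tend to infinity. Choose $x^k\in\Lambda_k$ where the distance is at least $R_k/2$, and form the limit maps $g$ and $g'$. Their targets have the same $j$-th factor $Y_j^\omega$. Let $v,v':T_i^\omega\ra Y_j^\omega$ be their $j$-th coordinates on the $i$-slice through the base point, and let $t$ be the base point of $T_i^\omega$. Then $d(v,v')\leq1$ everywhere, and $v(t)\neq v'(t)$. By Lemma \ref{lemsplit}, the other coordinates of $g$ and $g'$ are constant on this slice.

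Let $I$ be the segment from $v(t)$ to $v'(t)$. Apply Lemma \ref{lemgeneric} to both maps, using for each the product of $I$ with the constant values of its other coordinates. We get a ray $\tau$ from $t$ such that $v(\tau(s))$ and $v'(\tau(s))$ are both at distance at least $cs$ from $I$. By Lemma \ref{lemdiverge} they are at least $2cs$ apart. For large $s$ this contradicts $d(v,v')\leq1$.
\end{proof}

\section{Quasi-isometries of subdirect products}

In this section $H$ and $H'$ are as in Theorem \ref{main}, except that we allow $n$ or $n'$ to be zero. We prove that theorem in a slightly stronger form.

\begin{theorem}\label{thmcenter}
Let $f:H\times\Z^k\ra H'\times\Z^{k'}$ be a quasi-isometry. Then $n=n'$ and $k=k'$. There are a permutation $\si$ and quasi-isometries $u_i:G_i\ra G'_{\si(i)}$ such that the $G'_{\si(i)}$-coordinate of $f(h)$ lies within bounded distance of $u_i(h_i)$, for all $h\in H\times\Z^k$. All constants depend only on the groups and on the quasi-isometry constants of $f$.
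\end{theorem}
\begin{proof}
Put $\hat H:=H\times\Z^k$, and fix a finite symmetric generating set $\Sigma$ of $\hat H$. Let $Y:=\prod G_j'$, and let $\bar f:\hat H\ra Y$ be $f$ followed by the projection.

Suppose $n\geq1$. Choose free subgroups $\Phi_i\subset L_i$ of rank two, and identify each with $T$. Identify $s\Phi_is^{-1}\subset L_i$ with $T$ by conjugation, for $s\in\Sigma$. Let $\Psi=\prod\Psi_i$ be any of the finitely many products in which each $\Psi_i$ is $\Phi_i$ or one of these conjugates. For $h\in\hat H$ define
$$
f_{h,\Psi}:T^n\ra Y,\qquad x\mapsto\bar f(hx).
$$

These maps have small fibers, with a constant independent of $h$ and $\Psi$. Indeed, $x\mapsto f(hx)$ is uniformly Lipschitz and uniformly finite-to-one. On an $R$-ball its $\Z^{k'}$-coordinate takes $O((R+1)^{k'})$ values. An $r$-ball of $Y$ has at most exponentially many points, and $H'$ injects into $Y$. Corollary \ref{corrank} now gives $n\leq n'$. By symmetry $n=n'$.

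Let $\si(h,\Psi)$ be the type of $f_{h,\Psi}$. We apply Proposition \ref{propcompare} three times, always to slices through the identity.

First, if $\Psi$ and $\Psi'$ differ in one factor only, the two maps agree on $n-1$ slices. So $\si(h,\Psi)$ does not depend on $\Psi$, and we call it $\si(h)$.

Second, for $s\in\Sigma$ and $t\in\Phi_i$, the points $hst$ and $h(sts^{-1})$ are adjacent in $\hat H$. So $\si(hs)(i)=\si(h)(i)$ for all $i$. Hence $\si(h)$ is a constant permutation $\si$.

Third, suppose $h,h'\in\hat H$ have the same $i$-th coordinate. Then $a:=h^{-1}h'$ commutes with $\Phi_i$, so $h't=hta$ for all $t\in\Phi_i$. Thus $f_{h,\Phi}$ and $f_{h',\Phi}$ are at finite distance on the $i$-slice. Evaluating at the identity gives
\begin{equation}\label{eqnwelldefined}
d\big(\bar f_{\si(i)}(h),\bar f_{\si(i)}(h')\big)\leq D.
\end{equation}

For $g\in G_i$, choose $h\in\hat H$ with $h_i=g$, and put $u_i(g):=\bar f_{\si(i)}(h)$. By \eqref{eqnwelldefined}, the choice matters only up to distance $D$. Since $\Sigma$ projects to a generating set of $G_i$, the map $u_i$ is coarsely Lipschitz.

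Apply the same argument to a quasi-inverse of $f$. The composite of the two permutations is trivial, because $h_l$ is unbounded on $L_l$ while the other coordinates are constant there. So we obtain quasi-inverses for the $u_i$.

Finally, $f$ maps each coset of $\Z^k$ into a bounded neighborhood of a coset of $\Z^{k'}$. Comparing growth gives $k\leq k'$, and equality follows by symmetry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigidity}]
A quasi-isometry $\Gamma\ra H$ gives a proper cobounded quasi-action of $\Gamma$ on $H$. Theorem \ref{thmcenter} assigns a permutation to each element of $\Gamma$, and this assignment is a homomorphism. The constants are uniform, so its kernel quasi-acts on each $G_i$, compatibly with the surjection $H\ra G_i$. These quasi-actions are cobounded.

A cobounded quasi-action on a bushy tree of bounded valence is quasi-conjugate to an isometric action on a tree of the same kind \cite[Theorem 1]{msw}. A quasi-action on the hyperbolic plane which preserves the orientation of the boundary circle is quasi-conjugate to an isometric one, since uniformly quasisymmetric groups are quasisymmetrically conjugate to M\"obius groups \cite{mar}. Pass to a further finite index subgroup to arrange the orientation condition.

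The product of the quasi-conjugacies takes $H$ to a set at finite Hausdorff distance from an orbit. The orbit map is a coarse embedding, so the action is proper.
\end{proof}

\section{Products of free groups}

In this section all the factors $G_i$ and $G_i'$ are finitely generated nonabelian free groups. We first reduce the classification to a question about the quotients $Q_i$, and then answer that question when they are virtually nilpotent.

\subsection{Lifting quasi-isometries}

\begin{lemma}\label{lemlift}
Let $q:F\ra Q$ and $q':F'\ra Q'$ be non-injective epimorphisms from finitely generated nonabelian free groups. For each quasi-isometry $\varphi:Q\ra Q'$ there is a quasi-isometry $u:F\ra F'$ such that $q'u$ is at bounded distance from $\varphi q$.
\end{lemma}
\begin{proof}
Let $Z$ be a Cayley graph of $Q'$. Equivariantly replace each vertex of the Cayley trees of $F$ and $F'$ by a finite tree, so as to obtain trivalent trees $V$ and $V'$. Label their vertices by points of $Z$, using $\varphi q$ and $q'$ respectively, and write $p$ for both labelings. Choose $a$ so that adjacent vertices have labels at most $a$ apart, and so that both sets of labels are $a$-dense in $Z$.

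A \emph{branch} is a component of the complement of an open edge. Its \emph{root} is the endpoint of that edge which it contains.

The kernels of $q$ and $q'$ are nontrivial normal subgroups, so their limit sets are the whole boundaries. Hence every coset of the kernel meets every branch in infinitely many points. Up to translation there are only finitely many branches, and only finitely many cosets with label at a given bounded distance from that of the root. So there is an $\ell\geq1$ with the following property, in both trees. If a branch has root $r$, and $z\in Z$ satisfies $d(z,p(r))\leq a+1$, then the branch contains a vertex $v\neq r$ with $d(r,v)\leq\ell$ and $d(p(v),z)\leq a$.

Call a sequence $z_0,z_1,\dots$ in $Z$ \emph{slow} if consecutive terms are at most $1/\ell$ apart. Suppose it is slow and $z_0=p(r)$. Applying the property above repeatedly, we find a ray $r=r_0,r_1,\dots$ in the branch such that
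\begin{equation}\label{eqntrack}
d(p(r_t),z_t)\leq b:=a+a\ell+2\qquad\text{for all }t.
\end{equation}
The branch is the disjoint union of this ray and of side branches, one attached at each $r_t$.

Call a branch of $V$ and a branch of $V'$ \emph{matched} if the labels of their roots $r,r'$ are at most $e:=2b+2a$ apart. Given a matched pair, choose a slow sequence $z_0,\dots,z_J$ from $p(r)$ to $p(r')$, with $J:=\lceil e\ell\rceil$. Choose rays $(r_t)$ and $(r'_t)$ satisfying \eqref{eqntrack} for the sequences
\begin{gather*}
z_0,z_0,z_1,z_1,\dots,z_J,z_J,\ z_J,z_J,\dots\\
z_J,\dots,z_1,z_0,z_0,z_1,\dots,z_J,\ z_J,z_J,\dots
\end{gather*}
respectively. The two sequences differ by a permutation $\pi$ of the first $2J+2$ indices. Put $u(r_t):=r'_{\pi(t)}$. These two vertices have labels at most $2b$ apart, so their side branches are matched. Repeat the construction in each such pair of side branches.

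To begin, choose an edge of $V$ and an edge of $V'$ whose two pairs of complementary branches are matched. The recursion then defines a bijection $u$ between the vertex sets, which changes labels by at most $2b$. Both $u$ and $u^{-1}$ take adjacent vertices to vertices at most $4J+5$ apart. So $u$ is bi-Lipschitz.
\end{proof}

\begin{proposition}\label{propcriterion}
Finitely generated full subdirect products $H$ and $H'$ of nonabelian free groups are quasi-isometric if and only if $n=n'$ and, after reordering, there are quasi-isometries $\varphi_i:Q_i\ra Q'_i$ whose product takes $\ol H$ to a set at finite Hausdorff distance from $\ol{H'}$.
\end{proposition}
\begin{proof}
Given the $\varphi_i$, lift them by Lemma \ref{lemlift}. The distance from a point of $\prod G_i$ to $H$ equals the distance from its image to $\ol H$, and likewise for $H'$. So the product of the lifts takes $H$ to a set at finite Hausdorff distance from $H'$. This gives a coarse equivalence $H\ra H'$, hence a quasi-isometry.

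Conversely, let $f:H\ra H'$ be a quasi-isometry, with $u_i$ as in Theorem \ref{main}. For $h\in H$ and $l\in L_i$, all coordinates of $f(h)^{-1}f(hl)\in H'$ other than the $i$-th are uniformly bounded. Two elements of $H'$ which agree in those coordinates differ by an element of $L_i'$. So $f(h)^{-1}f(hl)$ lies in one of finitely many cosets of $L_i'$. It follows that $u_i$ maps cosets of $L_i$ uniformly close to cosets of $L_i'$. The same holds for its quasi-inverse. The induced maps $\varphi_i:Q_i\ra Q_i'$ have the required property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fiber}]
The fiber product $F\times_QF$ is finitely generated because $Q$ is finitely presented. Here $Q_1=Q_2=Q$, and $\ol H$ is the diagonal. Apply Proposition \ref{propcriterion}, taking $\varphi_1=\varphi_2$ for the converse.
\end{proof}

\subsection{Rigidity of models}
For a vector valued function $\psi$ on a group, put $\Delta_g\psi(x):=\psi(gx)-\psi(x)$. Say that $\psi$ has \emph{degree less than $d$} if all its $d$-fold differences vanish. A bounded function of finite degree is constant, as one sees along the sequences $g^kx$.

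On a simply connected nilpotent Lie group, polynomials have finite degree, because translations act unipotently on them. Conversely, a locally bounded function of finite degree is a polynomial. Indeed, by Fr\'echet's theorem it is a polynomial of bounded degree in each Malcev coordinate separately.

\begin{lemma}\label{lemhyers}
Let $N$ be a simply connected nilpotent Lie group, and let $\psi:N\ra\R^k$ be locally bounded. Suppose $\|\Delta_{g_1}\cdots\Delta_{g_d}\psi\|_\infty\leq K$ for all $g_1,\dots,g_d\in N$. Then $\psi$ is at bounded distance from a polynomial.
\end{lemma}
\begin{proof}
We show by induction that $\psi=P+b$, where $P$ has degree less than $d$ and $\|b\|_\infty\leq C_dK$. Such a $P$ is locally bounded, so this suffices. For $d=1$ take $P=\psi(1)$.

Let $d\geq2$, and let $\mu$ be a two-sided invariant mean on $N$, viewed as a discrete group. By induction $\Delta_g\psi=P_g+b_g$, where $P_g$ has degree less than $d-1$ and the $b_g$ are uniformly bounded. Normalize by $\mu(b_g)=0$. This makes the decomposition unique, so the identity $\Delta_{gh}\psi(x)=\Delta_g\psi(hx)+\Delta_h\psi(x)$ gives
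$$
b_{gh}(x)=b_g(hx)+b_h(x).
$$
Let $b(x)$ be minus the mean of $g\mapsto b_g(x)$. Averaging over $g$ gives $b_h=\Delta_hb$. So $\Delta_h(\psi-b)=P_h$ for all $h$, and $\psi-b$ has degree less than $d$.
\end{proof}

\begin{proposition}\label{propmodel}
Let $(N_1,\dots,N_n;M)$ and $(N'_1,\dots,N'_n;M')$ satisfy \eqref{eqnmodel}. Let $\varphi_j:N_j\ra N_j'$ be quasi-isometries whose product $\varphi$ takes $M$ to a set at finite Hausdorff distance from $M'$. Then the two models are isomorphic.
\end{proposition}
\begin{proof}
If $n\leq1$, all the groups are trivial, so assume $n\geq2$. Let $N':=\prod N_j'$, with lower central series $\gamma_1=N'\supset\gamma_2\supset\cdots$. Put
$$
M_t:=M'\gamma_t,\qquad K_j^t:=M_t\cap N_j'.
$$
These are closed connected subgroups. Since $[M_t,M_t]\subset M_{t+1}$, the quotient $A_t:=M_t/M_{t+1}$ is a vector group. Let $\chi:M_t\ra A_t$ be the projection. The subgroup $K_j^t$ is normal in $N'$, because $M_t$ projects onto $N_j'$. We have $K_j^1=N_j'$, and $K_j^t=1$ for large $t$.

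We claim that for each $t$, after moving the $\varphi_j$ a bounded distance, we can write
\begin{equation}\label{eqninduct}
\varphi_j=p_j\lambda_j,\qquad p_j:N_j\ra N_j'\ \text{ polynomial},\qquad\lambda_j:N_j\ra K_j^t.
\end{equation}
This is trivial for $t=1$. Assume it for $t$, and let $p$ be the product of the $p_j$.

The group $\prod K_j^t$ is normal in $N'$ and contained in $M_t$. So $M_tp(x)=M_t\varphi(x)$, and $p(M)$ lies in a bounded neighborhood of $M_t$. By \eqref{eqncoset}, $p(M)\subset M_ta$ for some $a\in N'$. Replace $\varphi$ and $p$ by $\varphi a^{-1}$ and $pa^{-1}$, and conjugate the $\lambda_j$ accordingly. Now $p(M)$ and $\varphi(M)$ lie in $M_t$.

Since $\varphi(M)$ is boundedly close to $M'\subset\ker\chi$, the function
\begin{equation}\label{eqnfunctional}
\chi(\varphi(x))=\chi(p(x))+\sum_j\psi_j(x_j),\qquad\psi_j:=\chi\circ\lambda_j,
\end{equation}
is bounded on $M$.

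Fix $i$. For each $j\neq i$, apply to \eqref{eqnfunctional} a difference operator $\Delta_{m}$ with $m\in M$ and $m_j=1$. This kills the $j$-th term of the sum. By \eqref{eqnmodel}, the coordinate $m_i$ can be prescribed arbitrarily. A fixed number of further differences kills the polynomial $\chi\circ p$. So $\psi_i$ satisfies the hypothesis of Lemma \ref{lemhyers}, and we get $\psi_i=P_i+b_i$. Here $P_i$ is polynomial, $b_i$ is bounded, and both take values in $\chi(K_i^t)$.

Let $s:\chi(K_i^t)\ra K_i^t$ be a polynomial section of $\chi$. Then $\lambda_i\,s(b_i)^{-1}=s(P_i)\lambda_i'$, where $\lambda_i'$ takes values in $K_i^t\cap\ker\chi=K_i^{t+1}$. Replace $\varphi_i$ by $\varphi_i\,s(b_i)^{-1}$, and $p_i$ by $p_i\,s(P_i)$. Doing this for every $i$ proves \eqref{eqninduct} for $t+1$.

We may therefore assume that $\varphi$ is polynomial. It is coarsely Lipschitz, so for each $g$ the polynomial map $x\mapsto\varphi(x)^{-1}\varphi(xg)$ is bounded, hence constant. It follows that $\theta(x):=\varphi(x)\varphi(1)^{-1}$ is a homomorphism. It is a product of homomorphisms $\theta_j:N_j\ra N_j'$. Each $\theta_j$ is a quasi-isometry, and hence an isomorphism. By \eqref{eqncoset}, $\theta(M)\subset M'$. By symmetry $\dim M=\dim M'$, so $\theta(M)=M'$.
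\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
Let $G$ be a finitely presented subgroup of a product of free groups. If $G$ meets a factor trivially, that factor can be discarded. Do this as long as possible, and replace each remaining factor by the projection of $G$. Then $G\subset\Z^k\times\prod G_i$, with each $G_i$ finitely generated, free and nonabelian, and $G$ meets every factor nontrivially.

The subgroup $A:=G\cap\Z^k$ has finite index in $\Z^k$. So $A\times H$ has finite index in $G$, where $H:=G\cap\prod G_i$. The group $H$ is finitely presented. It is a full subdirect product of its projections, which have finite index in the $G_i$. This proves the first assertion.

If $\Z^k\times H$ and $\Z^{k'}\times H'$ are quasi-isometric, then Theorem \ref{thmcenter} shows that $k=k'$ and that $H$ is quasi-isometric to $H'$. By Proposition \ref{propcriterion} and Section \ref{secsubdirect}, the hypothesis of Proposition \ref{propmodel} holds. So the models are isomorphic.

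Conversely, an isomorphism of models gives quasi-isometries $Q_i\ra Q_i'$ whose product takes $\ol H$ to a set at finite Hausdorff distance from $\ol{H'}$. By Proposition \ref{propcriterion}, $H$ and $H'$ are quasi-isometric.
\end{proof}

\end{document}
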